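\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}

\begin{document}

\title{Minimal log discrepancies over a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conjectures of Birkar and Shokurov predict that a lower bound for the log discrepancies of a Fano type contraction over a point of the base yields a Cartier divisor through that point whose log canonical threshold is bounded below, and a bounded complement with no log canonical centre over that point. Both were recently proved for pairs which are $\varepsilon$-lc everywhere. We prove them in all dimensions assuming the bound only over the point, for DCC and for finite rational coefficient sets respectively. We also prove the conjecture of Han and Luo on divisors computing minimal log discrepancies when the minimal log discrepancy is zero, and the ACC near zero for exceptionally non-canonical pairs.
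\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,B)$ be a log canonical pair, let $f\colon X\to Z$ be a contraction with $\dim Z>0$, and let $z\in Z$ be a closed point. The \emph{minimal log discrepancy over $z$}, denoted by $\mld_z(X/Z,B)$, is the infimum of the log discrepancies $A_{X,B}(E)$ of the divisors $E$ whose centres lie in $f^{-1}(z)$. If $(X,B+cf^*H)$ is log canonical for an effective Cartier divisor $H$ through $z$, then $\mld_z(X/Z,B)\geq c$. This paper is about the converse.

Conjectures of Birkar and Shokurov predict such a converse, with uniform constants, for contractions of Fano type, together with a matching statement about complements. They tie minimal log discrepancies to log canonical thresholds, which are much better understood: thresholds satisfy the ACC \cite{HMX14}, whereas the ACC for minimal log discrepancies is open and, after \cite{Lan26}, would imply the termination of flips.

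The conjectures were proved by Birkar when $Z$ is a curve \cite{Bir23} and by Chen when $Z$ is a surface \cite{Che24}. Recently, OpenAI \cite{Ope26a,Ope26b} proved them in all dimensions for pairs which are $\varepsilon$-lc, that is, when the lower bound holds for \emph{all} divisors over $X$. In the pointwise form of the problem one bounds only $\mld_z(X/Z,B)$. This is the form treated for surfaces in \cite{CH21} and for toric contractions in \cite{Amb22}; over curves see \cite{BC}. It allows log canonical centres, and divisors with arbitrarily small log discrepancies, whose images pass through $z$. Example \ref{exa:horizontal} shows that the difference is real.

Our first main result settles the pointwise form for DCC coefficients.

\begin{thm}\label{thm:main1}
Let $n$ be a positive integer, let $\varepsilon>0$ and let $\Gamma\subseteq[0,1]$ be a DCC set. Then there exists $c>0$ with the following property.

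Let $(X,B)$ be a log canonical pair of dimension $n$ with coefficients in $\Gamma$, and let $f\colon X\to Z$ be a contraction such that $\dim Z>0$, $X$ is of Fano type over $Z$ and $-(K_X+B)$ is nef over $Z$. Let $z\in Z$ be a closed point with $\mld_z(X/Z,B)\geq\varepsilon$. Then, after shrinking $Z$ around $z$, there exists an effective Cartier divisor $H$ through $z$ such that $(X,B+cf^*H)$ is log canonical.
\end{thm}

\begin{cor}\label{cor:complements}
In Theorem \ref{thm:main1} assume that $\Gamma$ is a finite set of rational numbers. Then there exists a positive integer $N$, depending only on $n$, $\varepsilon$ and $\Gamma$, such that over a neighbourhood of $z$ there is a log canonical pair $(X,B^+)$ with
$$B^+\geq B,\qquad N(K_X+B^+)\sim0\qquad\text{and}\qquad\mld_z(X/Z,B^+)\geq1/N.$$
\end{cor}

The second result concerns divisors which compute minimal log discrepancies. Musta\c t\u a and Nakamura \cite{MN18} conjectured that on a fixed germ one can choose such a divisor $E$ with $A_X(E)$ bounded. Han and Luo \cite{HLuo23} conjectured that the bound depends only on the dimension and on a DCC set of coefficients, and proved this for surfaces; for terminal threefolds see \cite{HLL}. We prove their conjecture in all dimensions when the minimal log discrepancy vanishes.

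\begin{thm}\label{thm:main2}
Let $n$ be a positive integer and let $\Gamma\subseteq[0,1]$ be a DCC set. Then there exists $\ell>0$ with the following property.

Let $(X,B)$ be a log canonical pair of dimension $n$ with coefficients in $\Gamma$, such that $K_X$ is $\Q$-Cartier. Then each log canonical centre of $(X,B)$ is the centre of a divisor $E$ with $A_{X,B}(E)=0$ and $A_X(E)\leq\ell$.
\end{thm}

Finally, Han and Liu \cite{HLiu25} reduced the termination of flips to the terminal case together with the ACC for minimal log discrepancies of \emph{exceptionally non-canonical} pairs. These are non-canonical pairs having only one exceptional divisor with log discrepancy at most $1$. They proved this ACC in dimension three. The case $N=1$ of the next result gives it near zero in all dimensions.

\begin{thm}\label{thm:main3}
Let $n$ and $N$ be positive integers and let $\Gamma\subseteq[0,1]$ be a DCC set. Then there exists $\varepsilon_0>0$ with the following property.

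Consider all klt pairs $(X,B)$ of dimension $n$ with coefficients in $\Gamma$ which have at most $N$ exceptional divisors with log discrepancy at most $1$. Then the set of all numbers $A_{X,B}(E)\leq\varepsilon_0$, with $E$ exceptional over $X$, satisfies the ACC. If $\Gamma$ is finite, then this set has no accumulation point other than $0$.
\end{thm}

We do not prove Theorem \ref{thm:main1} for arbitrary coefficients, nor that one can keep the bound $\varepsilon$ in Corollary \ref{cor:complements}, as conjectured in \cite{CH21}. The conjectures of Han--Luo and of Han--Liu are proved here only in the stated ranges.

The theorem of \cite{Ope26a} is an essential input. The three theorems rest on Proposition \ref{pro:stability}, which says that a lower bound for the minimal log discrepancy at a single point survives, up to a uniform loss, a small increase of the coefficients. For Theorem \ref{thm:main1}, this lets us turn divisors with small log discrepancies into log canonical places, until the problem can be restricted to a log canonical centre on which the known results apply. Raising coefficients to $1$ and lifting from plt centres are techniques from the theory of complements \cite{PS09,Bir19}. Truncation by powers of the maximal ideal is familiar from \cite{dFEM10}, and the last step in the proof of Theorem \ref{thm:main3} follows the approach of \cite{HLS}.

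\section{Preliminaries}\label{sec:prelim}

All varieties are quasi-projective over $\C$. A \emph{contraction} is a projective morphism $f\colon X\to Z$ of normal varieties with $f_*\OO_X=\OO_Z$.

\subsection{Pairs}

We follow \cite{KM98}. In a pair $(X,B)$ the divisor $B$ is an effective $\R$-divisor. A \emph{divisor over $X$} is a prime divisor on some birational model of $X$, possibly on $X$ itself. We write $A_X$ for $A_{X,0}$. A pair is \emph{$\varepsilon$-lc} if $A_{X,B}(E)\geq\varepsilon$ for every divisor $E$ over $X$. For a scheme point $x\in X$ of positive codimension, $\mld_x(X,B)$ is the infimum of $A_{X,B}(E)$ over all $E$ with centre $\overline{\{x\}}$. Given a morphism $X\to Z$, the \emph{image} of $E$ in $Z$ is the image of its centre.

We say that $X$ is \emph{of Fano type over $Z$} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample over $Z$. By \cite{BCHM10}, such an $X$ has a small $\Q$-factorialisation, its nef $\R$-divisors are semiample over $Z$, and one can run a terminating MMP over $Z$ for any $\R$-Cartier $\R$-divisor. These operations preserve the Fano type property.

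\subsection{Extractions}\label{sub:extraction}

Let $(X,B)$ be log canonical with $X$ klt and $\Q$-factorial. Given finitely many exceptional divisors with $A_{X,B}<1$, there is a projective birational morphism $Y\to X$ from a $\Q$-factorial klt variety whose exceptional divisors are exactly the given ones: apply \cite[Corollary 1.4.3]{BCHM10} to $(X,(1-s)B)$ for $0<s\ll1$. As $X$ is $\Q$-factorial, the exceptional locus is the union of these divisors. If there is only one of them, $E$, then $-E$ is ample over $X$. If $X$ is of Fano type over $Z$ and $-(K_X+B)$ is nef over $Z$, then $Y$ is of Fano type over $Z$, see \cite[2.13]{Bir19}.

\subsection{Adjunction}\label{sub:adjunction}

Let $(V,\Sigma+F)$ be a log canonical pair, where $F$ is a normal prime divisor, and write $(K_V+\Sigma+F)|_F=K_F+\Sigma_F$. For each divisor $G$ over $F$ there is an exceptional divisor $G'$ over $V$ with the same centre and with $A_{V,\Sigma+F}(G')=A_{F,\Sigma_F}(G)$. Indeed, take a log resolution on which $G$ is a stratum contained in the strict transform of $F$, and blow it up.

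Assume that the pair is plt and that $V$ is $\Q$-factorial. Let $m$ be the order of the cyclic quotient singularity of $V$ at the generic point of a prime divisor $P\subseteq F$. Then $mF$ is Cartier at that point, and the coefficient of $P$ in $\Sigma_F$ is $(m-1+\sum k_ib_i)/m$, where the $b_i$ are the coefficients of $\Sigma$ and $k_i\in\Z_{\geq0}$; see \cite[Chapter 16]{Kol92}.

\subsection{Ascending chain conditions}

For a DCC set $\Gamma\subseteq[0,1]$, let $\Gamma_+$ be the set of finite sums of elements of $\Gamma\cup\{1\}$; it is again a DCC set. We use \cite[Theorems 1.1 and 1.5]{HMX14} in the following form.

\begin{thm}\label{thm:HMX}
Given $n$ and $\Gamma$, there exists $\eta=\eta(n,\Gamma)\in(0,\frac12]$ such that the following holds for varieties $Y$ of dimension at most $n$.
\begin{enumerate}[\normalfont (a)]
\item Let $(Y,\Delta)$ be a pair and let $M\geq0$ be $\R$-Cartier, where $\Delta$ and $M$ have coefficients in $\Gamma_+$. If $(Y,\Delta+(1-\eta)M)$ is log canonical at a point, then so is $(Y,\Delta+M)$.
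\item Let $(Y,\Delta+bS)$ be a projective log canonical pair, where $\Delta$ has coefficients in $\Gamma_+$ and $S\neq0$ is reduced and has no common components with $\Delta$. If $K_Y+\Delta+bS\equiv0$ and $b\geq1-\eta$, then $b=1$.
\end{enumerate}
\end{thm}

\subsection{Cartier divisors on $\varepsilon$-lc pairs}

The following is the main theorem of \cite{Ope26a} for the identity contraction, which is the only case we need.

\begin{thm}\label{thm:cartier}
Given $n$ and $\varepsilon>0$, there exists $c>0$ such that for every $\varepsilon$-lc pair $(X,B)$ with $1\leq\dim X\leq n$ and every closed point $x\in X$ there is, near $x$, an effective Cartier divisor $H$ through $x$ such that $(X,B+cH)$ is log canonical at $x$.
\end{thm}

We also need the main theorem of \cite{BC}, which extends \cite[Theorem 1.1]{Bir23}.

\begin{thm}\label{thm:BC}
Given $n$ and $\varepsilon>0$, there exists $\delta>0$ with the following property. Let $(X,B)$ be a log canonical pair of dimension at most $n$ with rational coefficients, and let $f\colon X\to Z$ be a contraction such that $X$ is of Fano type over $Z$ and $K_X+B\sim_\Q0$ over $Z$. Assume that $A_{X,B}(E)\geq\varepsilon$ whenever the image of $E$ is a proper subset of $Z$. Then the generalised pair $(Z,B_Z+M_Z)$ given by the canonical bundle formula is generalised $\delta$-lc.
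\end{thm}

These two results combine as in \cite{Che24}.

\begin{lem}\label{lem:vertical}
In the setting of Theorem \ref{thm:BC}, assume that $\dim Z>0$ and let $z\in Z$ be a closed point. Then, after shrinking $Z$ around $z$, there is an effective Cartier divisor $H$ through $z$ such that $(X,B+cf^*H)$ is log canonical, where $c>0$ depends only on $n$ and $\varepsilon$.
\end{lem}

\begin{proof}
We use the standard properties of the canonical bundle formula \cite{Amb04,FG14}. We may assume that $Z$ is affine. Let $\nu\colon Z'\to Z$ be a log resolution on which the moduli part descends. Then $M_{Z'}$ is nef and big over $Z$, and all log discrepancies of the sub-pair $(Z',B_{Z'})$ are at least $\delta$. Hence there is $0\leq G\sim_\Q M_{Z'}$ such that $(Z',B_{Z'}+2G)$ is sub-klt. By convexity, all log discrepancies of $(Z',B_{Z'}+G)$ are at least $\delta/2$. This sub-pair is the crepant pullback of a pair $(Z,\Delta)$, and Theorem \ref{thm:cartier} gives $H$ such that $(Z,\Delta+cH)$ is log canonical near $z$. Then $(Z',B_{Z'}+c\nu^*H)$ is sub-lc over a neighbourhood of $z$, and so $(X,B+cf^*H)$ is log canonical there.
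\end{proof}

\section{Increasing the coefficients}\label{sec:increasing}

We first show that the hypothesis of Theorem \ref{thm:cartier} is needed only at one point, provided that the underlying variety has mild singularities.

\begin{lem}\label{lem:truncation}
Given $n$ and $\varepsilon>0$, there exists $c=c(n,\varepsilon)\in(0,1]$ with the following property. Let $X$ be an $\varepsilon$-lc variety of dimension at most $n$, let $(X,B)$ be a log canonical pair, and let $x\in X$ be a point of positive codimension with $\mld_x(X,B)\geq\varepsilon$. Then there is, near $x$, an effective Cartier divisor $H$ through $x$ such that $(X,B+cH)$ is log canonical at $x$.
\end{lem}

\begin{proof}
We may assume that $\varepsilon\leq\frac12$ and that $X$ is affine. Let $c\leq1$ be as in Theorem \ref{thm:cartier}. Let $\m$ be the ideal of $\overline{\{x\}}$, and let $t$ be the log canonical threshold of $\m$ with respect to $(X,B)$ at $x$. It suffices to show that $t\geq c$, since then a general element of $\m$ defines $H$.

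Both $t$ and $\mld_x(X,B)$ are computed on a log resolution of $(X,B)$ and $\m$, by divisors with centre $\overline{\{x\}}$. Hence they do not change when we cut by $\dim\overline{\{x\}}$ general hyperplanes and pass to a point of $\overline{\{x\}}$ on the section. The section is again $\varepsilon$-lc, so we may assume that $x$ is closed.

Let $E$ be a divisor with centre $x$ such that $A_{X,B}(E)=t\ord_E\m$. As $B$ is effective and $\R$-Cartier, after shrinking $X$ we may write $B=\sum b_j\ddiv f_j$ with $b_j>0$ and $f_j$ regular. Fix a positive integer $k$ with $k\geq\ord_Ef_j$ for all $j$, and set $\mathfrak b_j:=(f_j)+\m^k$. Then $\ord_E\mathfrak b_j=\ord_Ef_j$. Moreover, for every divisor $G$ over $X$ we have
\begin{equation}\label{eq:trunc}
A_X(G)-\sum b_j\ord_G\mathfrak b_j\geq\varepsilon.
\end{equation}
Indeed, the left-hand side is at least $A_{X,B}(G)$ if the centre of $G$ is $x$, and equals $A_X(G)$ otherwise.

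Choose a positive integer $m$ with $m\geq2b_j$ for all $j$, let $D_j$ be the sum of the divisors of $m$ general elements of $\mathfrak b_j$, and set $B':=\sum\frac{b_j}mD_j$. By \eqref{eq:trunc} and by Bertini's theorem on a log resolution of the ideals $\mathfrak b_j$, the pair $(X,B')$ is $\varepsilon$-lc. Theorem \ref{thm:cartier} gives $H'$ through $x$ such that $(X,B'+cH')$ is log canonical at $x$. Since $\ord_EB'\geq\ord_EB$, we obtain
$$t\ord_E\m=A_{X,B}(E)\geq A_{X,B'}(E)\geq c\ord_EH'\geq c\ord_E\m,$$
and thus $t\geq c$.
\end{proof}

The next result is the main tool of the paper. Its constants do not depend on the singularities of $Y$.

\begin{prop}\label{pro:stability}
Given $n$, $\varepsilon>0$ and a DCC set $\Gamma\subseteq[0,1]$, there exist $\eta,\varepsilon'\in(0,\frac12]$ with the following property. Let $Y$ be a $\Q$-factorial klt variety of dimension $n$, and let $\Theta$ and $M$ be effective divisors with coefficients in $\Gamma\cup\{1\}$ such that $(Y,\Theta+(1-\eta)M)$ is log canonical. Then $(Y,\Theta+M)$ is log canonical, and for each point $y\in Y$ of positive codimension,
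$$\mld_y\big(Y,\Theta+(1-\eta)M\big)\geq\varepsilon\quad\text{implies}\quad\mld_y(Y,\Theta+M)\geq\varepsilon'.$$
\end{prop}

\begin{proof}
With the notation of Theorem \ref{thm:HMX} and Lemma \ref{lem:truncation}, set in this order
\begin{gather*}
\delta:=\eta(n,\Gamma),\qquad c:=c\big(n,\min\{\delta,\varepsilon\}\big),\\
\eta:=\tfrac12\min\big\{\delta,\eta(n,\Gamma\cup\{1-\delta,c\})\big\},\qquad\varepsilon':=c\eta.
\end{gather*}
The pair $(Y,\Theta+M)$ is log canonical by Theorem \ref{thm:HMX}(a).

\medskip

\emph{Step 1.}
Let $\rho\colon V\to Y$ extract the finitely many exceptional divisors $S_j$ with $A_Y(S_j)\leq\delta$. Then $V$ is $\delta$-lc. Let $\Theta_V$ and $M_V$ be the strict transforms, set $S:=\sum S_j$, and write
\begin{equation}\label{eq:crepant}
K_V+\Theta_V+M_V+\sum(1-a_j)S_j=\rho^*(K_Y+\Theta+M).
\end{equation}
Then $0\leq a_j\leq\delta$. Hence by Theorem \ref{thm:HMX}(a) the pair $(V,\Omega)$ is log canonical, where
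$$\Omega:=\Theta_V+M_V+S.$$

Let $S'$ be the sum of those $S_j$ with $a_j\leq\eta$, and set $S'':=S-S'$. As $(Y,M)$ is log canonical, we have $\ord_{S_j}M\leq A_Y(S_j)\leq1$. Therefore
$$A_{Y,\Theta+(1-\eta)M}(S_j)\leq\min\{\delta,a_j+\eta\}.$$
Consequently, the boundary of the crepant pullback of $(Y,\Theta+(1-\eta)M)$ to $V$ is at least
$$\Omega^-:=\Theta_V+(1-\delta)S''+(1-2\eta)(M_V+S').$$

\medskip

\emph{Step 2.}
Assume that $\mld_y(Y,\Theta+(1-\eta)M)\geq\varepsilon$. Let $G$ be a divisor with centre $\overline{\{y\}}$, and let $v$ be the generic point of its centre on $V$. Then $\mld_v(V,\Omega^-)\geq\varepsilon$ by Step 1. Lemma \ref{lem:truncation} gives a Cartier divisor $H$ through $v$ such that $(V,\Omega^-+cH)$ is log canonical at $v$. By Theorem \ref{thm:HMX}(a), applied to the divisor $M_V+S'$, the pair $(V,\Omega-\delta S''+cH)$ is log canonical at $v$. As $\ord_GH\geq1$, this yields
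$$A_{V,\Omega}(G)+\delta\ord_GS''\geq c.$$
Both summands are non-negative, so \eqref{eq:crepant} gives
\begin{align*}
A_{Y,\Theta+M}(G)&=A_{V,\Omega}(G)+\sum a_j\ord_GS_j\\
&\geq A_{V,\Omega}(G)+\eta\ord_GS''\geq\eta c,
\end{align*}
as required.
\end{proof}

\begin{exa}
The DCC assumption is needed in Proposition \ref{pro:stability} and in Theorem \ref{thm:main2}. On $\mathbb A^2$ with coordinates $u,v$ let $M=(v=0)$ and $\Theta=\frac1k(v=u^k)$. Then $(\mathbb A^2,\Theta+M)$ is log canonical, with minimal log discrepancy $0$ at the origin. On the other hand, $\Theta+(1-\frac1k)M$ has multiplicity $1$, so its minimal log discrepancy at the origin is $1$. In particular, every log canonical place $E$ of $(\mathbb A^2,\Theta+M)$ centred at the origin has $A_{\mathbb A^2}(E)\geq\ord_EM\geq k$.
\end{exa}

\section{Log canonical centres and contractions}\label{sec:centres}

We begin with an example which shows that log canonical centres cannot be avoided in our setting.

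\begin{exa}\label{exa:horizontal}
Let $X$ be the product of $\mathbb A^1$ and the quotient singularity $\frac1r(1,1)$, and let $x$ be a singular closed point. Then $\mld_x(X,0)=1+\frac2r$, whereas the blowup of the singular line gives a divisor $F$ with $A_X(F)=\frac2r$. If $(X,B^+)$ is log canonical and $N(K_X+B^+)\sim0$ with $N<\frac r2$, then $F$ is a log canonical place of $(X,B^+)$. Thus the pair in Corollary \ref{cor:complements} cannot in general be chosen klt.
\end{exa}

In the rest of this section $Z$ is an affine variety of positive dimension and $z\in Z$ is a closed point.

\begin{dfn}
A pair $(Y,\Theta)$ with a contraction $Y\to Z$ is \emph{admissible} if it is log canonical, $Y$ is $\Q$-factorial and of Fano type over $Z$, and $-(K_Y+\Theta)$ is nef over $Z$.
\end{dfn}

\begin{lem}\label{lem:trivial}
Let $(Y,\Theta)$ be admissible.
\begin{enumerate}[\normalfont (a)]
\item There is $G\geq0$ such that $K_Y+\Theta+G\sim_\R0$ over $Z$ and $A_{Y,\Theta+G}\geq\frac12A_{Y,\Theta}$.
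\item There is a $\Q$-divisor $\Delta\geq0$ such that $K_Y+\Delta\sim_\Q0$ over $Z$ and $\frac14A_{Y,\Theta}\leq A_{Y,\Delta}\leq2A_{Y,\Theta}$.
\end{enumerate}
\end{lem}

\begin{proof}
As $-(K_Y+\Theta)$ is semiample, we can choose $0\leq G\sim_\R-(K_Y+\Theta)$ such that $(Y,\Theta+2G)$ is log canonical. Then (a) follows by convexity.

Set $\Delta_1:=\Theta+G$. The boundaries $\Delta$ supported on $\Supp\Delta_1$ such that $(Y,\Delta)$ is log canonical and $K_Y+\Delta\equiv0$ over $Z$ form a rational polytope. Choose a rational point $\Delta$ in the smallest face containing $\Delta_1$, so close to $\Delta_1$ that $2\Delta-\Delta_1$ and $2\Delta_1-\Delta$ lie in the polytope. Then $\frac12A_{Y,\Delta_1}\leq A_{Y,\Delta}\leq2A_{Y,\Delta_1}$. As $Y$ is of Fano type over $Z$, we have $K_Y+\Delta\sim_\Q0$ over $Z$, and (b) follows.
\end{proof}

The next lemma creates a log canonical place while retaining control over $z$.

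\begin{lem}\label{lem:raising}
Given $n$, $\varepsilon>0$ and a DCC set $\Gamma\subseteq[0,1]$, there exist $\eta,\varepsilon'\in(0,\frac12]$ with the following property. Let $(Y,\Theta)$ be an admissible pair of dimension $n$ with coefficients in $\Gamma\cup\{1\}$ and with $\mld_z(Y/Z,\Theta)\geq\varepsilon$. Let $F$ be a divisor over $Y$ with $A_{Y,\Theta}(F)\leq\eta$. Then there is an admissible pair $(Y',\Theta')$ with coefficients in $\Gamma\cup\{1\}$, where $Y'$ is birational to $Y$ over $Z$, such that
$$A_{Y',\Theta'}\leq A_{Y,\Theta},\qquad A_{Y',\Theta'}(F)=0\qquad\text{and}\qquad\mld_z(Y'/Z,\Theta')\geq\varepsilon'.$$
\end{lem}

\begin{proof}
Take $\eta$ and $\varepsilon'$ as in Proposition \ref{pro:stability} for $n$, $\varepsilon/2$ and $\Gamma$; by construction $\eta\leq\eta(n,\Gamma)$. Set $a:=A_{Y,\Theta}(F)$. After a crepant extraction as in \S\ref{sub:extraction}, we may assume that $F$ is a divisor on $Y$ and that $\Theta=\Theta_1+(1-a)F$. Here $\Theta_1$ has coefficients in $\Gamma\cup\{1\}$ and does not contain $F$.

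Run an MMP over $Z$ for $-(K_Y+\Theta_1+F)$, and let $Y'$ be its output. Denote strict transforms on $Y'$ by a prime, and set $\Theta':=\Theta_1'+F'$. Let $G$ be as in Lemma \ref{lem:trivial}(a). As $K_Y+\Theta+G\sim_\R0$ over $Z$, the pairs $(Y,\Theta+G)$ and $(Y',\Theta_1'+(1-a)F'+G')$ have the same log discrepancies. Hence $(Y',\Theta_1'+(1-\eta)F')$ is log canonical, with minimal log discrepancy at least $\varepsilon/2$ over $z$. We apply Proposition \ref{pro:stability} at all points of the fibre over $z$, and infer that $(Y',\Theta')$ is log canonical and $\mld_z(Y'/Z,\Theta')\geq\varepsilon'$.

Suppose that the MMP ends with a Mori fibre space $Y'\to T$. Then $K_{Y'}+\Theta_1'+F'$ is ample over $T$, whereas $K_{Y'}+\Theta_1'+(1-a)F'\equiv-G'$ over $T$. Thus $F'$ dominates $T$, and $K_{Y'}+\Theta_1'+bF'\equiv0$ over $T$ for some $b\in[1-a,1)$. On a general fibre this contradicts Theorem \ref{thm:HMX}(b).

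Therefore $-(K_{Y'}+\Theta')$ is nef over $Z$, and $(Y',\Theta')$ is admissible. The Negativity lemma gives $A_{Y',\Theta'}\leq A_{Y,\Theta_1+F}\leq A_{Y,\Theta}$, and in particular $A_{Y',\Theta'}(F)=0$.
\end{proof}

We now treat the situation in which there is no need to apply Lemma \ref{lem:raising} any further. Here the coefficients are arbitrary.

\begin{prop}\label{pro:lifting}
Given $n$ and $\eta>0$, there exists $c>0$ with the following property. Let $(Y,\Theta)$ be an admissible pair of dimension $n$, with contraction $f\colon Y\to Z$. Let $W\ni z$ be a subvariety of positive dimension which is either $Z$ or the image of a log canonical place of $(Y,\Theta)$. Assume that $A_{Y,\Theta}(E)\geq\eta$ whenever the image of $E$ is a proper subset of $W$. Then, after shrinking $Z$ around $z$, there is an effective Cartier divisor $H$ through $z$ such that $(Y,\Theta+cf^*H)$ is log canonical.
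\end{prop}

\begin{proof}
Let $\Delta$ be as in Lemma \ref{lem:trivial}(b). The pair $(Y,\Delta)$ has the same log canonical places as $(Y,\Theta)$, and satisfies the assumption with $\eta/4$ in place of $\eta$. If $(Y,\Delta+cf^*H)$ is log canonical, then so is $(Y,\Theta+\frac c2f^*H)$. Hence it suffices to treat $(Y,\Delta)$. If $W=Z$ we conclude by Lemma \ref{lem:vertical}, so assume that $W\neq Z$.

\medskip

\emph{Step 1.}
In this step we select a log canonical place by the usual tie-breaking argument.

Fix a klt pair $(Y,\Delta_0)$ with rational coefficients such that $L:=-(K_Y+\Delta_0)$ is ample over $Z$. Let $\mu\colon Y'\to Y$ be a log resolution of $(Y,\Delta+\Delta_0)$ and of $\mathcal I_W\cdot\OO_Y$, on which some log canonical place of $(Y,\Delta)$ with image $W$ appears. Let $E_j$ be the components of the corresponding simple normal crossings divisor, and write
$$a_j:=A_{Y,\Delta}(E_j),\qquad b_j:=A_{Y,\Delta_0}(E_j),\qquad\mathcal I_W\cdot\OO_{Y'}=\OO_{Y'}\big({-}\textstyle\sum w_jE_j\big).$$
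Choose a $\Q$-divisor $P=\sum p_jE_j$ with $0<p_j<b_j$ such that $\frac12\mu^*L-P$ is ample over $Z$. After perturbing $P$, we may assume that
$$t:=\min\big\{(b_j-p_j)/w_j\mid a_j=0\text{ and }w_j>0\big\}$$
is attained for exactly one index, and we let $F$ be the corresponding divisor. It is a log canonical place of $(Y,\Delta)$ whose image lies in $W$, hence its image equals $W$. For a small rational number $s>0$, the number
$$d_j:=(1-s)a_j+s(b_j-p_j-tw_j)$$
is zero if $E_j=F$ and positive otherwise. The divisor $s\big(\frac12\mu^*L-P-t\sum w_jE_j\big)$ is ample over $Z$; let $R$ be a general effective $\Q$-divisor with small coefficients which is $\Q$-linearly equivalent to it. Then
$$K_{Y'}+\sum(1-d_j)E_j+R\sim_\Q-\tfrac s2\mu^*L\quad\text{over }Z.$$
Thus $\Lambda:=\mu_*\big(\sum(1-d_j)E_j+R\big)$ is effective, $-(K_Y+\Lambda)$ is ample over $Z$, and $(Y,\Lambda)$ is log canonical with $F$ as its only log canonical place.

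If $F$ is a divisor on $Y$, set $V:=Y$ and $\Sigma:=\Lambda-F$. Otherwise let $g\colon V\to Y$ extract $F$, and set $\Sigma:=(1-u)g_*^{-1}\Lambda$ for a small rational number $u>0$. In the latter case
$$K_V+\Sigma+F=g^*\big(K_Y+(1-u)\Lambda\big)+uA_Y(F)F,$$
and $-F$ is ample over $Y$. Hence in both cases
\begin{equation}\label{eq:plt}
(V,\Sigma+F)\text{ is plt and }{-}(K_V+\Sigma+F)\text{ is ample over }Z.
\end{equation}

\medskip

\emph{Step 2.}
In this step we construct $H$.

Let $h\colon V\to Z$ be the induced contraction. By \eqref{eq:plt} the divisor $F$ is normal, and $R^1h_*\OO_V(-F)=0$ by the Kawamata--Viehweg vanishing. So $\OO_Z\to h_*\OO_F$ is surjective. Therefore $W$ is normal and $h|_F\colon F\to W$ is a contraction. Moreover, $F$ is of Fano type over $W$ by \eqref{eq:plt} and adjunction.

Let $(V,\Delta_V+F)$ be the crepant pullback of $(Y,\Delta)$, and let $(F,\Delta_F)$ be obtained from it by adjunction. Then $K_F+\Delta_F\sim_\Q0$ over $W$. By \S\ref{sub:adjunction} the pair $(F,\Delta_F)$ is log canonical, and each divisor over $F$ which does not dominate $W$ has log discrepancy at least $\eta/4$. By Lemma \ref{lem:vertical}, after shrinking $Z$ there is an effective principal divisor $H_W$ on $W$ through $z$ such that
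\begin{equation}\label{eq:onF}
\big(F,\Delta_F+c(h|_F)^*H_W\big)\text{ is log canonical,}
\end{equation}
where $c>0$ is a rational number depending only on $n$ and $\eta$. Lift the equation of $H_W$ to $Z$, and let $H$ be the divisor of the lift. Then $H$ passes through $z$ and does not contain $W$.

\medskip

\emph{Step 3.}
For a rational number $0<\lambda<1$ set
$$\Omega_\lambda:=(1-\lambda)(\Delta_V+ch^*H)+\lambda\Sigma.$$
By \eqref{eq:plt} and \eqref{eq:onF}, adjunction of $(V,\Omega_\lambda+F)$ to $F$ gives a klt pair. Hence $(V,\Omega_\lambda+F)$ is plt near $F$ by \cite[Theorem 5.50]{KM98}. The divisor $-(K_V+\Omega_\lambda+F)$ is ample over $Z$, so the non-klt locus of this pair meets $h^{-1}(z)$ in a connected set by \cite[Theorem 17.4]{Kol92}. That set contains $F\cap h^{-1}(z)$ as a non-empty open and closed subset, and is therefore equal to it. Thus $(V,\Omega_\lambda+F)$ is plt near $h^{-1}(z)$.

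Letting $\lambda\to0$, we find that $(V,\Delta_V+F+ch^*H)$ is log canonical near $h^{-1}(z)$. Hence $(Y,\Delta+cf^*H)$ is log canonical over a neighbourhood of $z$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
\emph{Step 1.}
Set $\varepsilon_0:=\varepsilon$. For $0\leq k\leq n$ let $\eta_k$ and $\varepsilon_{k+1}$ be the constants of Lemma \ref{lem:raising} for $n$, $\varepsilon_k$ and $\Gamma$. We may assume that $Z$ is affine. We construct admissible pairs $(Y_k,\Theta_k)$ with coefficients in $\Gamma\cup\{1\}$, with $Y_k$ birational to $X$ over $Z$, such that
\begin{equation}\label{eq:induction}
A_{Y_k,\Theta_k}\leq A_{X,B}\quad\text{and}\quad\mld_z(Y_k/Z,\Theta_k)\geq\varepsilon_k.
\end{equation}
Let $(Y_0,\Theta_0)$ be a small $\Q$-factorialisation of $(X,B)$, and set $W_0:=Z$.

Assume that $(Y_k,\Theta_k)$ and a subvariety $W_k\ni z$ have been constructed. Suppose that there is a divisor $F$ with $A_{Y_k,\Theta_k}(F)\leq\eta_k$ whose image $W_{k+1}$ satisfies $z\in W_{k+1}\subsetneq W_k$. Then we let $(Y_{k+1},\Theta_{k+1})$ be the pair given by Lemma \ref{lem:raising}. It satisfies \eqref{eq:induction}, and $W_{k+1}$ is the image of one of its log canonical places. In particular, $W_{k+1}\neq\{z\}$. If there is no such $F$, we stop. As the dimension of $W_k$ drops at each step, we stop at some $k<n$.

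\medskip

\emph{Step 2.}
Fix this $k$ and a log resolution of $(Y_k,\Theta_k)$. A divisor with log discrepancy less than $1$ has as its centre on the resolution a stratum of the simple normal crossings boundary. Hence such divisors have only finitely many images in $Z$, and after shrinking $Z$ we may assume that all these images contain $z$. Then $A_{Y_k,\Theta_k}(E)\geq\eta_k$ whenever the image of $E$ is a proper subset of $W_k$.

Proposition \ref{pro:lifting} now gives, after shrinking $Z$ again, an effective Cartier divisor $H$ through $z$ and a constant $c_k>0$ depending only on $n$ and $\eta_k$, such that
$$A_{X,B}(E)\geq A_{Y_k,\Theta_k}(E)\geq c_k\ord_Ef^*H$$
for every divisor $E$ over $X$. The theorem follows with $c:=\min_{0\leq k<n}c_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complements}]
In Theorem \ref{thm:main1} we may assume that $c=1/q$ for a positive integer $q$ and that $H$ is principal. The pair $(X,B+cf^*H)$ is log canonical, its coefficients lie in a fixed finite set of rational numbers, and $-(K_X+B+cf^*H)$ is nef over $Z$. By the boundedness of log canonical complements \cite[Theorem 1.8]{Bir19}, there is $N$ depending only on $n$ and this finite set such that, over a neighbourhood of $z$, there is a log canonical pair $(X,B')$ with $B'\geq B+cf^*H$ and $N(K_X+B')\sim0$. We may assume that $q$ divides $N$. Then $B^+:=B'-cf^*H$ has the required properties, since every divisor centred over $z$ has $A_{X,B^+}\geq c$.
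\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
\emph{Step 1.}
Let $G$ be a log canonical place of $(X,B)$ with the given centre. Let $\pi\colon Y\to X$ be a $\Q$-factorial dlt modification of $(X,0)$, and write $K_Y+D=\pi^*(K_X+B)$. Then $Y$ is klt and $A_X\leq A_Y$. Every $\pi$-exceptional divisor is a log canonical place of $(X,0)$, hence of $(X,B)$, so $D$ has coefficients in $\Gamma\cup\{1\}$. Let $y$ be the generic point of the centre of $G$ on $Y$. It suffices to find a log canonical place $E$ of $(Y,D)$ with centre $\overline{\{y\}}$ and with $A_Y(E)$ bounded. If $y$ has codimension one, then $A_Y(G)=1$, so we assume that it does not.

\medskip

\emph{Step 2.}
Set $\delta:=\eta(n,\Gamma)$, and let $\eta$ be the constant of Proposition \ref{pro:stability} for $n$, $\delta$ and $\Gamma$. As $\mld_y(Y,D)=0$, that proposition with $\Theta=0$ and $M=D$ shows that $\mld_y(Y,(1-\eta)D)<\delta$. Hence there is a divisor $E$ with centre $\overline{\{y\}}$ such that
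\begin{equation}\label{eq:small}
a+\eta\ord_ED<\delta,\quad\text{where }a:=A_{Y,D}(E).
\end{equation}

We claim that $a=0$. Let $V\to Y$ extract $E$, and let $D_V$ be the strict transform of $D$. The pair $(V,D_V+(1-a)E)$ is the crepant pullback of $(Y,D)$, and $a<\delta$. So $(V,D_V+E)$ is log canonical by Theorem \ref{thm:HMX}(a). The fibre over $y$ lies in the exceptional locus $E$, hence $\ord_GE>0$. Since
$$0\leq A_{V,D_V+E}(G)=-a\ord_GE,$$
the claim follows. Now \eqref{eq:small} gives $A_Y(E)=\ord_ED<\delta/\eta$, and we take $\ell:=\max\{1,\delta/\eta\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
\emph{Step 1.}
Set $\gamma_0:=\frac12$. For $0\leq j\leq N$ let $\eta_j$ and $\varepsilon_j'$ be the constants of Proposition \ref{pro:stability} for $n$, $\gamma_j$ and $\Gamma$, and set $\gamma_{j+1}:=\min\{\eta_j,\gamma_j/2\}$. Put $\varepsilon_0:=\gamma_{N+1}$ and $\delta:=\min_j\varepsilon_j'$.

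Let $(X,B)$ be as in the theorem, and let $E$ be an exceptional divisor with $a:=A_{X,B}(E)\leq\varepsilon_0$. Passing to a small $\Q$-factorialisation, we may assume that $X$ is $\Q$-factorial. One of the $N+1$ intervals $(\gamma_{j+1},\gamma_j]$ contains no log discrepancy of an exceptional divisor; fix such an index $j$. Let $\pi\colon Y\to X$ extract all exceptional divisors with log discrepancy at most $\gamma_{j+1}$. Let $S$ be their sum, which contains $E$, and let $B_Y$ be the strict transform of $B$.

The pair $(Y,B_Y+(1-\eta_j)S)$ is klt, and its minimal log discrepancy is at least $\gamma_j$ at every point of codimension at least two. By Proposition \ref{pro:stability},
\begin{equation}\label{eq:deltaplt}
A_{Y,B_Y+S}(G)\geq\delta\quad\text{for every exceptional divisor }G\text{ over }Y.
\end{equation}
So $(Y,B_Y+S)$ is plt, and the components of $S$ are normal and disjoint. As $S$ is the exceptional locus of $\pi$ and the fibres of $\pi$ are connected, their images are disjoint as well. After shrinking $X$ around $\pi(E)$ we may assume that $S=E$, and then $-E$ is ample over $X$.

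\medskip

\emph{Step 2.}
Write $K_E+B_E=(K_Y+B_Y+E)|_E$; this divisor is numerically equivalent to $aE|_E$ over $X$. By \eqref{eq:deltaplt} and \S\ref{sub:adjunction}, the pair $(E,B_E)$ is $\delta$-lc. In particular, all integers $m$ in \S\ref{sub:adjunction} are at most $1/\delta$. Hence the coefficients of $B_E$ lie in a fixed DCC set $\Gamma'$, which is finite if $\Gamma$ is. Moreover, for $q:=\lfloor1/\delta\rfloor!$ the divisor $qE$ is Cartier outside a subset of codimension at least two in $E$.

Let $T$ be a general fibre of $E\to\pi(E)$, and set $B_T:=B_E|_T$. Then $\dim T>0$, the pair $(T,B_T)$ is $\delta$-lc, and $-(K_T+B_T)$ is ample. Such varieties $T$ form a bounded family by \cite[Theorem 1.1]{Bir21}. Hence there is a general complete intersection curve $C$ of very ample divisors on $T$ with $-K_T\cdot C\leq d$, where $d$ depends only on $n$ and $\delta$. The curve $C$ lies in the smooth locus of $T$, and $qE$ is Cartier near $C$. Therefore
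$$a=\frac\alpha\beta,\quad\text{where}\quad\alpha:=-K_T\cdot C-B_T\cdot C>0\quad\text{and}\quad\beta:=-E\cdot C\in\tfrac1q\Z_{>0}.$$
Here $-K_T\cdot C\in\{1,\dots,d\}$ and $B_T\cdot C\in\Gamma'_+$. So $\alpha$ belongs to a fixed ACC set, which is finite if $\Gamma$ is.

Any sequence of such pairs $(\alpha,\beta)$ has a subsequence along which $\alpha$ is non-increasing and $\beta$ is non-decreasing. This proves the ACC. If $\Gamma$ is finite, then only finitely many of the quotients $\alpha/\beta$ exceed a given positive number, which proves the last assertion.
\end{proof}

\end{document}
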